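\documentclass[oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\MT}{\mathcal{MTM}}
\newcommand{\Li}{\mathrm{Li}}
\newcommand{\Lim}{\mathrm{Li}^{\mathfrak{m}}}
\newcommand{\bk}{\mathbf{k}}

\begin{document}
\title{Multiple Landen values and the motivic Galois group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the motivic multiple polylogarithms at $(\sqrt{5}-1)/2$ with indices in $\{1,2,3\}$ form a basis of the real effective periods of mixed Tate motives over the ring of integers of $\Q(\sqrt5)$. This is the motivic form of Broadhurst's conjecture on multiple Landen values. It also completes the list of the rings of $S$-integers whose mixed Tate motives are generated by paths on $\mathbb{P}^{1}\setminus\{0,1,\infty\}$.
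\end{abstract}
\maketitle

\section{Introduction}

This paper determines the periods of mixed Tate motives over the ring of integers of $\Q(\sqrt5)$, in answer to a conjecture of Broadhurst. The conjecture is modelled on what is known over $\Z$ and over a few cyclotomic rings, so we recall these cases first.

Put $V=\mathbb{P}^{1}\setminus\{0,1,\infty\}$ and $\zeta_N=e^{2\pi i/N}$. For an index $\bk=(k_1,\dots,k_r)$ of weight $|\bk|=k_1+\dots+k_r$, put
\[
\Li_{\bk}(z)=\sum_{0<n_1<\dots<n_r}\frac{z^{n_r}}{n_1^{k_1}\cdots n_r^{k_r}}.
\]
These numbers are periods of the torsor of paths on $V$ from $0$ to $z$, and we write $\Lim_{\bk}(z)$ for their motivic lifts. For a ring $R$ of $S$-integers in a number field, let $\MT(R)$ be the category of mixed Tate motives over $R$ and $\mathcal{U}_R$ the prounipotent part of its Galois group. Brown \cite{Brown} proved that the $\Lim_{\bk}(1)$ with $k_i\in\{2,3\}$ form a basis of the real effective periods of $\MT(\Z)$. Deligne \cite{Del10} (see also \cite{Glanois}) proved that the images of the $\Lim_{\bk}(z)$ span $\mathcal{O}(\mathcal{U}_R)$ for
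\begin{equation}\label{eq:deligne}
(R,z)=(\Z[1/2],-1),\quad(\Z[\zeta_3],\zeta_6),\quad(\Z[\zeta_3,1/3],\zeta_3),\quad(\Z[i,1/2],i).
\end{equation}
In each of these five cases $\mathcal{U}_R$ therefore acts faithfully on the fundamental groupoid of $V$. Moreover, $\mathcal{U}_R$ has been identified with a Grothendieck--Teichm\"uller group for $\Z[1/2]$ by Hirose \cite{Hirose}, and recently for $\Z$ \cite{OpenAI,Willwacher}.

We now leave the roots of unity. Put $\rho=(\sqrt5-1)/2$, so that $1-\rho=\rho^2$ and $\Z[\rho]$ is the ring of integers of $\Q(\sqrt5)$. A \emph{multiple Landen value} of weight $n$ is a convergent iterated integral
\[
I(0;a_1,\dots,a_n;1)=\int_{0<t_1<\dots<t_n<1}\prod_{j=1}^n\frac{dt_j}{t_j-a_j}\qquad(a_j\in\{0,1,\rho^{-1},\rho^{-2}\}).
\]
Let $\mathcal{L}_n$ be the $\Q$-span of these numbers. It contains the multiple zeta values and the $\Li_{\bk}(\rho)$ of weight $n$. Let $\mathfrak{I}_m(n)$ be the set of indices of weight $n$ with all $k_i\le m$. The cardinality of $\mathfrak{I}_3(n)$ is the tribonacci number $T_n$ given by $\sum_n T_nt^n=1/(1-t-t^2-t^3)$.

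\begin{conjecture}[Broadhurst \cite{Landen}]\label{conj}
The numbers $\Li_{\bk}(\rho)$ with $\bk\in\mathfrak{I}_3(n)$ form a basis of $\mathcal{L}_n$. In particular, $\dim\mathcal{L}_n=T_n$.
\end{conjecture}

As with Hoffman's conjecture, the linear independence of the real numbers is a problem of transcendence, and we do not address it. We prove the rest. Let $\mathcal{H}(R)=\bigoplus_n\mathcal{H}_n(R)$ be the ring of real effective motivic periods of $\MT(R)$, where $R\subset\mathbb{R}$. Our main result is as follows.

\begin{thm}\label{thm:main}
The elements $\Lim_{\bk}(\rho)$ with $\bk\in\mathfrak{I}_3(n)$ form a basis of $\mathcal{H}_n(\Z[\rho])$. In particular, the motivic multiple Landen values of weight $n$ span $\mathcal{H}_n(\Z[\rho])$, which has dimension $T_n$.
\end{thm}

Thus Conjecture \ref{conj} is equivalent to the injectivity of the period map on $\mathcal{H}_n(\Z[\rho])$. For real numbers we obtain the following unconditional statements. The second one concerns the polylogarithm ladders at $\rho$, which Broadhurst also conjectured to lie in $\mathcal{L}_n$.

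\begin{cor}\label{cor}
\textup{(i)} The numbers $\Li_{\bk}(\rho)$ with $\bk\in\mathfrak{I}_3(n)$ span $\mathcal{L}_n$. In particular, every multiple zeta value of weight $n$ is a $\Q$-linear combination of them.

\textup{(ii)} Let $c_1,\dots,c_l$ be integers such that $\prod_j(1-\rho^j)^{c_j}$ is a power of $\rho$. Then $\sum_jc_j\,j^{1-n}\Li_n(\rho^j)\in\mathcal{L}_n$ for all $n\ge1$.
\end{cor}

Theorem \ref{thm:main} adds a sixth ring to the five above, which raises the question of how long the list is. By an \emph{$R$-integral base point} we mean a point of $V(R)$, or a tangential base point whose tangent vector is a unit of $R$.

\begin{problem}
For which rings of $S$-integers $R$ is $\MT(R)$ generated by the torsors of paths on $V$ between $R$-integral base points?
\end{problem}

It turns out that $\Z[\rho]$ was the only missing case.

\begin{thm}\label{thm:list}
These torsors generate $\MT(R)$ as a Tannakian category if and only if $R$ is one of
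\[
\Z,\quad\Z[1/2],\quad\Z[\zeta_3],\quad\Z[\zeta_3,1/3],\quad\Z[i,1/2],\quad\Z[\rho].
\]
\end{thm}

\begin{rem}
The bound $\dim\mathcal{L}_n\le T_n$ follows from the work of Deligne and Goncharov \cite{DG}. To our knowledge, the spanning assertion in Conjecture \ref{conj} had only been checked numerically in small weights \cite{Landen}. Multiple Landen values are cyclotomic multiple zeta values of level $5$ (see Au \cite{Au}). However, the motivic Galois action at level $5$ is not faithful \cite{Gon}, so there is no theorem of Deligne's type at that level from which to descend. Broadhurst also has a conjecture for the cubic field $\Q(\cos(2\pi/7))$ \cite{Watson}, which we do not prove.
\end{rem}

Let us explain the proof of Theorem \ref{thm:main}. It has some resemblance to the method of \cite{Hirose}. There an element of a Grothendieck--Teichm\"uller group is treated as an unknown group-like series. Its coefficients are constrained using the Kummer cover $t\mapsto t^2$ and an extra duality of the configuration, and the Galois image is then determined by the $2$-adically invertible system of Hirose and Sato \cite{HS}. We treat an element of the absolute Galois group in the same way, using the Kummer cover $t\mapsto t^5$ and the duality $t\mapsto1-t$, which exchanges $\rho$ and $\rho^2$. Our system is $5$-adically invertible, and it bounds the Galois image from below instead of from above.

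The prime $5$ is suggested by Landen's identity $\Li_2(\rho)+\log^2\rho=\frac35\zeta(2)$. Because of the denominator, the Galois group moves the path from $0$ to $\rho$ much more, $5$-adically, than it moves the path from $0$ to $1$. More precisely, $\mathrm{Gal}(\overline{\Q}/\Q(\sqrt5))$ acts on the completed $\F_5$-span of the paths from $0$ to $\rho$. This span is a copy of $\F_5\langle\langle X,Y\rangle\rangle$, and we prove the following (see Definition \ref{def:symbol} for the precise meaning).

\begin{thm}\label{thm:symbols}
There are three elements of $\Z[\mathrm{Gal}(\overline{\Q}/\Q(\sqrt5))]$ whose leading terms are the left multiplications by nonzero multiples of $X+2Y$, $[X,Y]$ and $[X,[X,Y]]$.
\end{thm}

Products of these three elements give a triangular matrix in every weight, and Theorem \ref{thm:main} follows. Arguments modulo a prime also underlie \cite{Del10} and \cite{Brown}, where they are applied to the infinitely many generators of the motivic Lie algebra. That finitely many Galois elements can replace those generators is suggested by the work of Sharifi \cite{Sharifi}.

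At the prime $2$, the same argument gives a basis of the motivic Euler sums. For real numbers and $z=-1$, this basis was conjectured by Zlobin \cite{Zlobin}.

\begin{thm}\label{thm:euler}
For $z=-1$ and for $z=1/2$, the elements $\Lim_{\bk}(z)$ with $\bk\in\mathfrak{I}_2(n)$ form a basis of $\mathcal{H}_n(\Z[1/2])$.
\end{thm}

Section \ref{sec:periods} collects what we need about motivic periods, and Section \ref{sec:galois} reviews the Galois action on paths. In Section \ref{sec:criterion} we give a criterion for the linear independence of motivic multiple polylogarithms. In Section \ref{sec:duality} we compute the Galois action at $\rho$ and prove Theorem \ref{thm:symbols}. The remaining results are proved in Section \ref{sec:proofs}.

\section{The ring of motivic periods}\label{sec:periods}

Let $F\subset\mathbb{C}$ be a number field with $r_1$ real and $r_2$ complex places, and put $G_F=\mathrm{Gal}(\overline{\Q}/F)$. Let $S$ be a finite set of primes of $F$ and $R=\mathcal{O}_{F,S}$. We say that $\Q(n)$ has weight $n$. We use the following facts from \cite[Sections 1--5]{DG} and \cite{Del89}.

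\begin{enumerate}
\item[(M1)] The category $\MT(R)$ has a canonical graded fiber functor $\omega$ and a Betti fiber functor $\omega_B$. We have $\mathrm{Aut}^{\otimes}(\omega)=\mathcal{U}_R\rtimes\mathbb{G}_m$. The graded Lie algebra $\mathfrak{u}_R$ of $\mathcal{U}_R$ is free, with $d_n$ generators of weight $n$, where
\[
d_1=r_1+r_2-1+|S|,\qquad d_n=r_2\ \ (n\text{ even}),\qquad d_n=r_1+r_2\ \ (n\ge3\text{ odd}).
\]
If $R'$ is obtained from $R$ by inverting more primes, then $\mathfrak{u}_{R'}\to\mathfrak{u}_R$ is surjective, and its kernel is generated as an ideal by elements of weight one.
\item[(M2)] For each prime $p$, the group $G_F$ acts on $\omega_B\otimes\Q_p$ by tensor automorphisms, through the $p$-adic realization.
\item[(M3)] Let $\Sigma\subset\mathbb{P}^1(F)$ be finite. The unipotent torsor of paths on $\mathbb{P}^1\setminus\Sigma$ between two $F$-rational, possibly tangential, base points is a scheme in $\MT(F)$ with the usual realizations. It lies in $\MT(R)$ if $\Sigma$ and the base points have good reduction over $R$. At a tangential base point, the local monodromy is a morphism from $\Q(1)$ to the fundamental group.
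\end{enumerate}

Let $M$ be an object of $\MT(R)$, and let $\xi\in\omega(M)^{\vee}$ and $\delta\in\omega_B(M)$. The \emph{motivic period} $[M,\xi,\delta]$ is the function $\psi\mapsto\langle\xi,\psi(\delta)\rangle$ on the scheme $\mathrm{Isom}^{\otimes}(\omega_B,\omega)$. Motivic periods are graded by the weight of $\xi$. The period map evaluates them at the comparison isomorphism. We call $M$ \emph{effective} if it is an iterated extension of objects $\Q(n)$ with $n\ge0$.

\begin{defn}
Suppose that $F\subset\mathbb{R}$, and let $c$ be complex conjugation. We define $\mathcal{H}(R)$ as the span of the $[M,\xi,\delta]$ with $M$ effective and $c\delta=\delta$.
\end{defn}

The next lemma is standard; compare \cite[Section 5]{DG}.

\begin{lem}\label{lem:dim}
We have $\mathcal{H}(R)\simeq\mathcal{O}(\mathcal{U}_R)\otimes\Q[t^2]$, where $t$ has weight one. In particular,
\[
\dim\mathcal{H}_n(\Z[\rho])=\#\mathfrak{I}_3(n),\qquad\dim\mathcal{H}_n(\Z[1/2])=\#\mathfrak{I}_2(n).
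\]
\end{lem}

\begin{proof}
Write $\tau$ for the action of $\mathbb{G}_m$ on $\omega$. The torsor $\mathrm{Isom}^{\otimes}(\omega_B,\omega)$ has a rational point. The involution $c$ acts on $\Q(1)$ by $-1$, so we can choose a rational point $\psi_0$ with $\psi_0c\psi_0^{-1}=\tau(-1)$. In the coordinates $\psi=u\tau(t)\psi_0$ with $u\in\mathcal{U}_R$, we have
\[
[M,\xi,\delta]=\sum_jt^j\langle\xi,uv_j\rangle,
\]
where $v_j$ is the component of weight $j$ of $\psi_0(\delta)$. If $M$ is effective and $c\delta=\delta$, then only even $j\ge0$ occur. Conversely, $t^2$ is a period of $\Q(2)$, and every element of $\mathcal{O}(\mathcal{U}_R)$ is a matrix coefficient of an effective object generated by a vector of weight zero. This proves the first assertion.

By (M1), the Hilbert series of $\mathcal{H}(R)$ is $(1-t^2)^{-1}(1-\sum_nd_nt^n)^{-1}$. For $\Z[\rho]$ we have $\sum_nd_nt^n=t+2t^3/(1-t^2)$, which gives $1/(1-t-t^2-t^3)$. For $\Z[1/2]$ we have $\sum_nd_nt^n=t/(1-t^2)$, which gives $1/(1-t-t^2)$.
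\end{proof}

Let $\vec0$ be the tangent vector $1$ at $0$, and $\vec1$ the tangent vector $-1$ at $1$. We compose paths from right to left. Let $\mathcal{A}$ be the completed group algebra of the motivic fundamental group of $(V,\vec0)$. For $z\in V(F)$, let $\mathcal{P}_z$ be the completed linear span of the motivic torsor of paths from $\vec0$ to $z$. It is a right $\mathcal{A}$-module, and $\omega(\mathcal{A})=\omega(\mathcal{P}_z)=\Q\langle\langle e_0,e_1\rangle\rangle$. For a path $\delta$ from $\vec0$ to $z$, we put
\begin{equation}\label{eq:Li}
\Lim_{\bk}(z)=(-1)^r[\mathcal{P}_z,\xi_{\bk},\delta],\qquad\xi_{\bk}=\text{the coefficient of }e_0^{k_r-1}e_1\cdots e_0^{k_1-1}e_1.
\end{equation}
For $0<z<1$ we take the straight path. For $z=-1$ we take a half turn around $0$ followed by the straight path. The period \eqref{eq:Li} does not change if $\delta$ is preceded by a loop around $0$, so it is real in both cases.

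Motivic multiple Landen values are defined in the same way, using the straight path from $\vec0$ to $\vec1$ on $\mathbb{P}^1\setminus\{0,1,\rho^{-1},\rho^{-2},\infty\}$. The differences of $0,1,\rho^{-1},\rho^{-2}$ are units of $\Z[\rho]$, so these periods lie in $\mathcal{H}(\Z[\rho])$ by (M3). The substitution $t\mapsto\rho t$ shows that $(-1)^r\Lim_{\bk}(\rho)$ is one of them.

\section{Review of the Galois action on paths}\label{sec:galois}

Fix a prime $p$. Let $\pi$ be the pro-$p$ fundamental group of $V_{\overline{\Q}}$ based at $\vec0$, and let $\delta_1$ be the straight path from $\vec0$ to $\vec1$. The group $\pi$ is free on the positive loop $x$ around $0$ and the positive loop $y$ around $1$, where $1$ is reached along $\delta_1$. We put
\[
\Lambda=\Z_p[[\pi]]=\Z_p\langle\langle X,Y\rangle\rangle,\qquad X=x-1,\quad Y=y-1,\qquad J=(X,Y).
\]
Let $\delta_z$ be the path from $\vec0$ to $z$ chosen above. For $\sigma\in G_F$, define $f_\sigma^z\in\pi$ by $\sigma(\delta_z)=\delta_zf_\sigma^z$. This includes the case $z=1$. Then $f_\sigma^1$ lies in the commutator subgroup of $\pi$, and
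\begin{equation}\label{eq:action}
\sigma(x)=x^{\chi(\sigma)},\qquad\sigma(y)=(f_\sigma^1)^{-1}y^{\chi(\sigma)}f_\sigma^1,\qquad\sigma(\delta_zv)=\delta_zf_\sigma^z\,\sigma(v)\quad(v\in\Lambda),
\end{equation}
where $\chi$ is the cyclotomic character (see \cite{Ihara,NW}). If $F\subset\mathbb{R}$, then $c(x)=x^{-1}$, $c(y)=y^{-1}$, and $f_c^z=1$ for $0<z\le1$.

Suppose that $\sigma$ fixes $\zeta_p$ and $\alpha\in\overline{\Q}^{\times}$. We define $\kappa_\sigma(\alpha)\in\F_p$ by $\sigma(\alpha^{1/p})=\zeta_p^{\kappa_\sigma(\alpha)}\alpha^{1/p}$. The Galois action on the Kummer cover $h^{1/p}$ gives the following standard fact.

\begin{enumerate}
\item[(K)] Let $h$ be an invertible function on a curve, and let $\delta$ be a path from a base point at which $h$ has leading coefficient $1$ to a point $b$. Suppose that $\sigma$ fixes the curve, $h$ and the two end points, and write $\sigma(\delta)=\delta f$. Then the winding number of $h$ along $f$ is congruent to $\varepsilon\kappa_\sigma(h(b))$ modulo $p$.
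\end{enumerate}
Here $\varepsilon$ is a sign that depends only on conventions, and its value plays no role. Taking $h=t$ and $h=1-t$, we get
\begin{equation}\label{eq:degree1}
f_\sigma^z\equiv1+\varepsilon\bigl(\kappa_\sigma(z)X+\kappa_\sigma(1-z)Y\bigr)\mod(p,J^2)\qquad(z\ne1).
\end{equation}

\begin{lem}[Duality]\label{lem:duality}
Let $\iota$ be the automorphism of $\pi$ that exchanges $x$ and $y$. For $z\in F$ with $0<z<1$ and $\sigma\in G_F$, we have
\[
f_\sigma^{1-z}=\iota\bigl(f_\sigma^z(f_\sigma^1)^{-1}\bigr),\qquad f_\sigma^1=\iota(f_\sigma^1)^{-1}.
\]
\end{lem}

\begin{proof}
The involution $t\mapsto1-t$ commutes with $\sigma$. It maps $\delta_z\delta_1^{-1}$ to $\delta_{1-z}$ and $\delta_1^{-1}$ to $\delta_1$, and it maps $\delta_1g\delta_1^{-1}$ to $\iota(g)$ for $g\in\pi$. Apply it to
\[
\sigma(\delta_z\delta_1^{-1})=\delta_z\delta_1^{-1}\cdot\delta_1f_\sigma^z(f_\sigma^1)^{-1}\delta_1^{-1}\quad\text{and}\quad\sigma(\delta_1^{-1})=\delta_1^{-1}\cdot\delta_1(f_\sigma^1)^{-1}\delta_1^{-1}.\qedhere
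\]
\end{proof}

\section{Construction of linearly independent periods}\label{sec:criterion}

In this section we fix $z\in V(F)$ and write $\delta=\delta_z$.

\begin{defn}\label{def:symbol}
Let $u\in\F_p\langle X,Y\rangle$ be homogeneous of degree $k$. We say that $\theta\in\Z[G_F]$ has \emph{symbol} $u$ if
\[
\theta(\delta v)\equiv\delta uv\mod\delta\,(p,J^{j+k+1})\qquad\text{for all }j\ge0\text{ and }v\in J^j.
\]
\end{defn}

If $\theta$ and $\theta'$ have symbols $u$ and $u'$, then $\theta\theta'$ has symbol $uu'$. We order the monomials of a given degree first by the number of letters $Y$, and then lexicographically with $X>Y$. This order is compatible with multiplication. The \emph{leading monomial} of a nonzero homogeneous polynomial is the largest monomial occurring in it.

\begin{prop}\label{prop:criterion}
Let $m\ge1$. Suppose that for each $k=1,\dots,m$ there is an element $\theta_k\in\Z[G_F]$ having a symbol $u_k$ with leading monomial $X^{k-1}Y$. Then the $\Lim_{\bk}(z)$ with all $k_i\le m$ are linearly independent over $\Q$.
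\end{prop}

\begin{proof}
Fix $n$ and put $\mathfrak{I}=\bigcup_{j\le n}\mathfrak{I}_m(j)$. Let $\mathcal{E}\subset\mathcal{A}$ be the image of $\Q(1)$ under the local monodromy at $0$. Its canonical realization is $\Q e_0$ and its Betti realization is $\Q\log x$. Let $M$ be the quotient of $\mathcal{P}_z$ by the sum of $\mathcal{P}_z\mathcal{E}$, $\mathcal{P}_z\mathcal{E}^m\mathcal{A}$ and the part of weight $>n$. This is an object of $\MT(F)$. The $\xi_{\bk}$ with $\bk\in\mathfrak{I}$ form a basis of $\omega(M)^{\vee}$, and $\Lim_{\bk}(z)=\pm[M,\xi_{\bk},\delta]$ for these $\bk$.

Since $\log x$ is $X$ times a unit of $\Q[[X]]$, we have
\[
\omega_B(M)\otimes\Q_p=\delta\overline{\Lambda}\otimes\Q,\qquad\overline{\Lambda}=\Lambda/(\Lambda X+\Lambda X^m\Lambda+J^{n+1}),
\]
and $G_F$ acts on this space by \eqref{eq:action}. The $\Z_p$-module $\overline{\Lambda}$ is free on the monomials
\[
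W_{\bk}=X^{k_r-1}Y\cdots X^{k_1-1}Y\qquad(\bk\in\mathfrak{I}).
\]
Put $\theta_{\bk}=\theta_{k_r}\cdots\theta_{k_1}$. Its symbol is $u_{k_r}\cdots u_{k_1}$, whose leading monomial is $W_{\bk}$. Thus, modulo $p$, the element $\theta_{\bk}(\delta)$ is a nonzero multiple of $\delta W_{\bk}$ plus terms that either have larger degree, or have the same degree and are smaller. Hence the $\theta_{\bk}(\delta)$ with $\bk\in\mathfrak{I}$ form a basis of $\delta\overline{\Lambda}/p$. By Nakayama's lemma, the orbit $G_F\delta$ spans $\omega_B(M)\otimes\Q_p$.

Now let $\xi\in\omega(M)^{\vee}$ satisfy $[M,\xi,\delta]=0$, and fix a rational point $\psi_0$ of $\mathrm{Isom}^{\otimes}(\omega_B,\omega)$. By (M2), $\psi_0\sigma$ is a $\Q_p$-point of this scheme for every $\sigma\in G_F$. Therefore $\langle\xi,\psi_0(\sigma\delta)\rangle=0$ for all $\sigma$, and so $\xi=0$.
\end{proof}

\section{Duality at the golden ratio}\label{sec:duality}

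In this section $F=\Q(\sqrt5)$, $p=5$ and $\zeta=\zeta_5$, so that $\rho=\zeta+\zeta^{-1}$. Let $w$ be the real fifth root of $\rho$, and put $K=\Q(\zeta,w)$. Since $\rho$ is a fundamental unit of $F$, it is not a fifth power in $F$, nor in the quadratic extension $\Q(\zeta)$. Hence $[K:\Q(\zeta)]=5$.

We compute in the ring $\Lambda_4=\Lambda/(5,J^4)$. In this ring, $\log$ and $\exp$ are defined, because they only involve the denominators $2$ and $3$. Put $A=\log x$ and $B=\log y$. By the Baker--Campbell--Hausdorff formula, the image in $\Lambda_4$ of an element of $\pi$ is the exponential of a Lie polynomial in $A$ and $B$.

Let $\sigma\in G_K$ and $z\in\{\rho,\rho^2,1\}$. Then $f_\sigma^z$ has no linear term in $\Lambda_4$. For $z\ne1$ this follows from \eqref{eq:degree1}, since $z$ and $1-z$ are fifth powers in $K$. We can therefore write
\begin{equation}\label{eq:expansion}
f_\sigma^z=1+\beta_\sigma(z)[A,B]+\gamma_\sigma(z)[A,[A,B]]+\gamma'_\sigma(z)[B,[B,A]]\qquad\text{in }\Lambda_4.
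\end{equation}
The next lemma is a special case of formulas of Ihara \cite{Ihara} for $z=1$, and of Nakamura and Wojtkowiak \cite{NW} in general. We include the proof.

\begin{lem}\label{lem:kummer}
Let $w_z\in\{w,w^2,1\}$ be the real fifth root of $z$. Then
\[
\beta_\sigma(z)=\varepsilon\sum_{a=1}^4a\,\kappa_\sigma(1-\zeta^aw_z),\qquad\gamma_\sigma(z)=\frac{\varepsilon}{2}\sum_{a=1}^4a^2\kappa_\sigma(1-\zeta^aw_z).
\]
\end{lem}

\begin{proof}
Let $N\subset\pi$ be the fundamental group of the cover $s^5=t$. It is free on $x^5$ and the elements $y_a=x^ayx^{-a}$ $(0\le a\le4)$, where $y_a$ is a loop around $s=\zeta^{-a}$. The path $\delta_z$ lifts to a path ending at $s=w_z$, and $\sigma$ fixes this end point. So $f_\sigma^z\in N$. By (K) applied to $h=1-\zeta^as$, the exponent of $y_a$ in $f_\sigma^z$ is congruent to $\varepsilon\kappa_\sigma(1-\zeta^aw_z)$ modulo $5$ for $1\le a\le4$.

Modulo the square of the two-sided ideal $(B)$ of $\Lambda_4$, we have $x^5=1$ and
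\[
y_a=1+B+a[A,B]+\frac{a^2}{2}[A,[A,B]].
\]
Moreover, $1+(B)/(B)^2$ is an abelian group of exponent $5$. It remains to compare coefficients with \eqref{eq:expansion}.
\end{proof}

\begin{lem}\label{lem:trivial}
For $\sigma\in G_K$, we have $f_\sigma^1=1$ in $\Lambda_4$ and $\gamma'_\sigma(\rho)=\gamma_\sigma(\rho^2)$.
\end{lem}

\begin{proof}
Using $1-\zeta^{-a}=-\zeta^{-a}(1-\zeta^a)$, we find
\[
\prod_{a=1}^4(1-\zeta^a)^a=-(1-\zeta)^5(1-\zeta^2)^5.
\]
Modulo fifth powers, we also have
\[
\prod_{a=1}^4(1-\zeta^a)^{a^2}\equiv\frac{(1-\zeta)(1-\zeta^4)}{(1-\zeta^2)(1-\zeta^3)}=\frac{2-\rho}{2+\rho^{-1}}=\rho^2=w^{10}.
\]
Both products are thus fifth powers in $K$, and Lemma \ref{lem:kummer} gives $\beta_\sigma(1)=\gamma_\sigma(1)=0$. The second formula of Lemma \ref{lem:duality} gives $\gamma'_\sigma(1)=-\gamma_\sigma(1)=0$. Hence $f_\sigma^1=1$ in $\Lambda_4$. Since $1-\rho=\rho^2$, the first formula of Lemma \ref{lem:duality} now reads $f_\sigma^{\rho^2}=\iota(f_\sigma^{\rho})$ in $\Lambda_4$, which gives the last assertion.
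\end{proof}

\begin{lem}\label{lem:frob}
There is an element $\sigma\in G_K$ such that
\[
f_\sigma^{\rho}=1+3\varepsilon[A,B]+\varepsilon[A,[A,B]]\qquad\text{in }\Lambda_4.
\]
\end{lem}

\begin{proof}
Modulo the prime $211$, the powers $55^a$ for $a=1,\dots,5$ are $55,71,107,188,1$, and $55+188\equiv2^5$. So $K$ has a prime $\mathfrak{l}$ with residue field $\F_{211}$ at which $\zeta\equiv55$ and $w\equiv2$. Let $\sigma\in G_K$ be a Frobenius element at $\mathfrak{l}$. For an $\mathfrak{l}$-unit $\alpha\in K$, we have $\alpha^{42}\equiv55^{\kappa_\sigma(\alpha)}$. Modulo $211$, we compute
\[
2^{42}\equiv55^3,\qquad3^{42}\equiv55^4,\qquad5^{42}\equiv55,\qquad17^{42}\equiv55^2.
\]
This gives the following table, in which the second and fourth rows are residues modulo $\mathfrak{l}$.
\[
\begin{array}{c|cccc}
a&1&2&3&4\\\hline
1-\zeta^aw&2\cdot3\cdot17&-1/3&-2&1/9\\
\kappa_\sigma(1-\zeta^aw)&4&1&3&2\\\hline
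1-\zeta^aw^2&-2^3&-2^3\cdot3^2&-5&-2^{10}\cdot3\\
\kappa_\sigma(1-\zeta^aw^2)&4&2&1&4
\end{array}
\]
By Lemmas \ref{lem:kummer} and \ref{lem:trivial}, we obtain in $\F_5$
\begin{align*}
\beta_\sigma(\rho)&=\varepsilon(4+2+9+8)=3\varepsilon,\\
\gamma_\sigma(\rho)&=\tfrac{\varepsilon}{2}(4+4+27+32)=\varepsilon,\\
\gamma'_\sigma(\rho)=\gamma_\sigma(\rho^2)&=\tfrac{\varepsilon}{2}(4+8+9+64)=0.\qedhere
\end{align*}
\end{proof}

\begin{rem}
The table also gives $\beta_\sigma(\rho^2)=\varepsilon(4+4+3+16)=-\beta_\sigma(\rho)$, as Lemma \ref{lem:duality} requires. Up to sign, the value of $\beta_\sigma(\rho)$ also agrees with Landen's identity, since $\frac35\cdot\frac{211^2-1}{24}=1113\equiv3\pmod5$.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:symbols}]
We take $z=\rho$. Let $g\in G_F$ and $1\le k\le3$, and suppose that $\chi(g)\equiv1\pmod5$ and $f_g^1\equiv1$ modulo $(5,J^{k+1})$. Since $x^5\equiv y^5\equiv1$ modulo $(5,J^5)$, formula \eqref{eq:action} shows that $g$ fixes $X$ and $Y$ modulo $(5,J^{k+2})$. Therefore
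\begin{equation}\label{eq:left}
g(\delta_\rho v)\equiv\delta_\rho f_g^{\rho}v\mod\delta_\rho(5,J^{j+k+1})\qquad(v\in J^j).
\end{equation}

Choose $\sigma_1\in G_{\Q(\zeta)}$ with $\sigma_1(w)=\zeta w$. Then \eqref{eq:left} holds for $g=\sigma_1$ and $k=1$, because $f_{\sigma_1}^1$ lies in the commutator subgroup. We have $\kappa_{\sigma_1}(\rho)=1$ and $\kappa_{\sigma_1}(1-\rho)=2$. By \eqref{eq:degree1}, the element $\theta_1=\sigma_1-1$ has symbol $\varepsilon(X+2Y)$.

Let $\sigma$ be as in Lemma \ref{lem:frob}. The field $K$ is stable under $c$, so $c\sigma c\in G_K$. By Lemma \ref{lem:trivial}, \eqref{eq:left} holds with $k=3$ for both $g=\sigma$ and $g=c\sigma c$. Since $c$ fixes $\delta_\rho$ and changes the signs of $A$ and $B$, we have
\[
f_{c\sigma c}^{\rho}=c(f_\sigma^{\rho})=1+3\varepsilon[A,B]-\varepsilon[A,[A,B]]\qquad\text{in }\Lambda_4.
\]
Finally, $A\equiv X$ and $B\equiv Y$ modulo $J^2$. Hence $\theta_2=\sigma-1$ has symbol $3\varepsilon[X,Y]$, and $\theta_3=\sigma-c\sigma c$ has symbol $2\varepsilon[X,[X,Y]]$.
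\end{proof}

\section{The proof of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The leading monomials of $X+2Y$, $[X,Y]$ and $[X,[X,Y]]$ are $Y$, $XY$ and $X^2Y$. By Theorem \ref{thm:symbols} and Proposition \ref{prop:criterion}, the $\Lim_{\bk}(\rho)$ with $\bk\in\mathfrak{I}_3(n)$ are linearly independent. They lie in $\mathcal{H}_n(\Z[\rho])$, which has dimension $\#\mathfrak{I}_3(n)$ by Lemma \ref{lem:dim}. So they form a basis.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part (i) follows from Theorem \ref{thm:main} by applying the period map.

For (ii), put $R=\Z[\rho]$, and let $R'$ be obtained from $R$ by inverting the primes that divide some $1-\rho^j$ with $j\le l$. Put
\[
\lambda_n=\sum_jc_j\,j^{1-n}\Lim_n(\rho^j)\in\mathcal{H}_n(R').
\]
By hypothesis, $\lambda_1$ is a multiple of $\log^{\mathfrak{m}}\rho$. We use the standard formula for the Galois action on classical polylogarithms: if $g\in\mathcal{U}_{R'}$ sends $\log^{\mathfrak{m}}z$ to $\log^{\mathfrak{m}}z+a$, then it sends $\Lim_n(z)$ to $\sum_{i<n}\frac{a^i}{i!}\Lim_{n-i}(z)$ plus a constant. Hence, if $g$ sends $\log^{\mathfrak{m}}\rho$ to $\log^{\mathfrak{m}}\rho+a$, then
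\[
g\lambda_n=\sum_{i<n}\frac{a^i}{i!}\lambda_{n-i}+\text{constant}.
\]
So the span $E$ of $1,\lambda_1,\lambda_2,\dots$ is stable under $\mathcal{U}_{R'}$.

Let $\nu$ be an element of weight one in the kernel of $\mathfrak{u}_{R'}\to\mathfrak{u}_R$. It kills $\log^{\mathfrak{m}}\rho$, and hence $\lambda_1$. By the formula above, it also kills $\lambda_n$ for $n\ge2$. As $E$ is stable, it is killed by the ideal that such elements $\nu$ generate. By (M1), this ideal is the whole kernel. Lemma \ref{lem:dim} then gives $\lambda_n\in\mathcal{H}_n(R)$, and we conclude by Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:list}]
The torsors generate $\MT(R)$ if and only if $\mathfrak{u}_R$ acts faithfully on them. For $R=\Z[\rho]$, set $t=0$ in Lemma \ref{lem:dim}. Theorem \ref{thm:main} then shows that $\mathcal{O}(\mathcal{U}_R)$ is spanned by matrix coefficients of $\mathcal{P}_\rho$, so the action is faithful. For the other five rings, faithfulness follows in the same way from Brown's theorem and from \eqref{eq:deligne}.

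Conversely, suppose that the action is faithful. The set $V(R)$ is finite by the theorem of Siegel and Mahler. Let $\mathcal{B}$ be the union of $V(R)$ and the six standard tangential base points. Rescaling a tangent vector only introduces a Kummer motive, on which elements of weight $\ge2$ act trivially. So an element of $\mathfrak{u}_R$ of weight $n\ge2$ is determined by its values on the canonical paths from $\vec0$ to the points of $\mathcal{B}$. These values are Lie polynomials of degree $n$ in $e_0$ and $e_1$. Thus the part of weight $n$ of $\mathfrak{u}_R$ has dimension $O(2^n)$. It follows that the Hilbert series $(1-\sum_nd_nt^n)^{-1}$ of its enveloping algebra converges for $0<t<1/2$. This means that
\[
\sum_nd_n2^{-n}=\frac{d_1}{2}+\frac{r_2}{2}+\frac{r_1}{6}\le1.
\]
Three cases remain: $F=\Q$ and $|S|\le1$; $F$ is real quadratic and $S=\emptyset$; $F$ is imaginary quadratic and $|S|\le1$. Below, $\nu_n$ denotes a generator of $\mathfrak{u}_R$ of weight $n$.

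Suppose that $R\ne\Z$ and $V(R)=\emptyset$. Then the torsors lie in the category generated by $\MT(\Z)$ and Kummer motives, and $\mathfrak{u}_{\Z}$ vanishes in weights $1$ and $2$. If $d_1>0$, then $[\nu_1,\nu_3]$ acts trivially. If $d_1=0$, then $F$ is imaginary quadratic and $\nu_2$ acts trivially. Both are impossible, so we may assume that $V(R)\ne\emptyset$.

If $F=\Q$, then $R=\Z[1/2]$, because $V(\F_2)$ is empty. If $F$ is real quadratic, a point of $V(R)$ is a root of a polynomial $T^2-aT+b$ with $b=\pm1$ and $1-a+b=\pm1$. The discriminant of this polynomial is $-3$ or $5$, so $R=\Z[\rho]$.

Let $F$ be imaginary quadratic and $z\in V(R)$. One of $z$, $1-z$ and $z/(z-1)$ is a unit at the prime in $S$, if there is one, and is therefore a root of unity. So $z$ is equivalent under $\mathrm{Aut}(V)$ to one of $-1$, $\pm i$, $\zeta_3^{\pm1}$, $\zeta_6^{\pm1}$. The points $\pm i$ force $R=\Z[i,1/2]$, and the points $\zeta_3^{\pm1}$ force $R=\Z[\zeta_3,1/3]$. Otherwise $V(R)\subset\{-1,2,1/2,\zeta_6^{\pm1}\}$. If $S=\emptyset$, this forces $R=\Z[\zeta_3]$. If $|S|=1$, then the torsors lie in the category generated by Kummer motives and by objects coming from $\MT(\Z[1/2])$ and $\MT(\Z[\zeta_3])$. Now $\mathfrak{u}_{\Z[1/2]}$ vanishes in weight $2$, and $\mathfrak{u}_{\Z[\zeta_3]}$ vanishes in weight $1$. Hence the nonzero element $[\nu_1,\nu_2]$ acts trivially, a contradiction.
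\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:euler}]
We take $F=\Q$ and $p=2$. Choose $\sigma\in G_{\Q}$ with $\chi(\sigma)\equiv5\pmod8$, so that $\kappa_\sigma(-1)=0$ and $\kappa_\sigma(2)=1$. By \eqref{eq:action}, $\sigma$ fixes $X$ and $Y$ modulo $(2,J^3)$. By \eqref{eq:degree1}, the element $\theta_1=\sigma-1$ therefore has a symbol $u_1$, where $u_1=X+Y$ for $z=1/2$ and $u_1=Y$ for $z=-1$.

We have $c(\delta_z)=\delta_zx^{\pm\eta}$, where $\eta=0$ for $z=1/2$ and $\eta=1$ for $z=-1$. Let $D$ be the derivation of $\F_2\langle X,Y\rangle$ with $D(X)=X^2$ and $D(Y)=Y^2$. Modulo $2$, the operator $c-1$ raises the $J$-adic filtration by one, and it induces $v\mapsto D(v)+\eta Xv$ on the associated graded space. Hence $(c-1)\theta_1-\theta_1(c-1)$ has symbol $D(u_1)+\eta[X,u_1]$. For both values of $z$, this equals $u_1^2+[X,Y]$. So
\[
\theta_2=(c-1)\theta_1-\theta_1(c-1)-\theta_1^2
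\]
has symbol $[X,Y]$. The theorem now follows from Proposition \ref{prop:criterion} with $m=2$ and Lemma \ref{lem:dim}.
\end{proof}

\end{document}
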